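\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\var}{\operatorname{var}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Strong mixing of linear processes]{A Helson--Sarason theorem for
non-Gaussian linear processes with applications to random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize strong mixing of a linear process with smooth,
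light-tailed, non-Gaussian innovations. It is equivalent to $\rho$-mixing,
and it holds if and only if the transfer function is a trigonometric
polynomial times the exponential of a complex function of vanishing mean
oscillation. No summability, causality or invertibility of the filter is
assumed beyond square summability. We prove a companion result for linear
random fields, and we show that the criterion fails unless the innovations
have finite Fisher information and an exponential moment.
\end{abstract}

\maketitle

\section{Introduction}
Let $(Z_j)$ be an iid sequence with mean zero and unit variance, and let
$a\in\ell^2(\Z)$ be real and non-zero. The linear process with filter $a$
and its transfer function are
\begin{equation}\label{eq:lin}
X_t=\sum_j a_{t-j}Z_j,\qquad A(z)=\sum_j a_jz^j,\quad z\in\T ,
\end{equation}
where $\T$ is the unit circle. We ask which filters make $(X_t)$ strongly
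mixing in the sense of Rosenblatt. This property is a standing hypothesis
in much of the limit theory for time series, and \eqref{eq:lin} is the basic
time series model.

For Gaussian innovations the answer is classical. Kolmogorov and Rozanov
\cite{KR} reduced the question to the angle between the linear spans of
past and future. Helson and Sarason \cite{HS,S72,S75} then showed that the
process is strongly mixing exactly when
\begin{equation}\label{eq:HS}
|A|=|Q|\,e^{w},
\end{equation}
where $Q$ is a polynomial and $w$ is a real function of vanishing mean
oscillation (VMO).

For other innovations the reduction to linear spans is not available. Even
a first order autoregression can fail to be strongly mixing if the noise is
discrete \cite{And}. Under smoothness assumptions on the noise, sufficient
conditions were developed by Chanda \cite{Cha}, Gorodetskii \cite{Gor},
Withers \cite{Wi} and Pham and Tran \cite{PT}; see also \cite{Dou} and the
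recent note \cite{Hei}. These conditions require fast decay of the
coefficients. To our knowledge, no necessary and sufficient condition for
strong mixing has been given for any non-Gaussian innovation law.

We give one for a class of laws that includes the Laplace, logistic and
Gumbel laws, finite normal mixtures, and gamma laws with shape larger than
$2$. For such non-Gaussian innovations, $(X_t)$ is strongly mixing if and
only if
\begin{equation}\label{eq:main}
A=z^\nu\,Q\,e^{h},\qquad \nu\in\Z,\quad
h\ \text{complex-valued and in VMO};
\end{equation}
see Theorem~\ref{thm:main}. Thus the phase of $A$, which plays no role in
\eqref{eq:HS}, has to be as regular as the logarithm of its modulus.
Theorem~\ref{thm:field} is the corresponding result for random fields.
Theorem~\ref{thm:sharp} shows that the assumptions on the innovations are
close to optimal.

The main step is a dimension-free inequality (Theorem~\ref{thm:key}). If two
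families of linear forms in $(Z_j)$ are close, in operator norm, to having
disjoint supports, then arbitrary functions of the two families are almost
uncorrelated. The converse step (Proposition~\ref{prop:nec}) is the only
place where non-Gaussianity is used.

Section~\ref{sec:prel} contains notation and the conditions on the
innovations. In Section~\ref{sec:leak} we introduce the leakage
coefficients of a filter and prove the inequality just mentioned. The main
results are stated in Section~\ref{sec:main} and illustrated in
Section~\ref{sec:ex}. Their proofs occupy
Sections~\ref{sec:p1}--\ref{sec:p3}.

\section{Preliminaries}\label{sec:prel}

\subsection{Linear fields and mixing coefficients}
We allow the indices in \eqref{eq:lin} to range over $\Z^d$, equipped with
the maximum norm. Then $A\in L^2(\T^d)$. For $b\in\ell^2=\ell^2(\Z^d)$ put
$\la b,Z\ra=\sum_jb_jZ_j$. For a closed subspace $H\subset\ell^2$, let
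$\F(H)$ be the completed $\sigma$-field generated by $\la b,Z\ra$, $b\in H$.

For $T\subset\Z^d$, let $H_T$ be the closed span of the vectors
$(a_{t-j})_j$, $t\in T$. Then $\F_T=\F(H_T)$ is generated by
$(X_t)_{t\in T}$. We write $P_T$ for the orthogonal projection onto $H_T$,
$\Pi_T$ for multiplication by the indicator of $T$, and $(e_j)$ for the
standard basis. Constants denoted by $C$ may change from line to line.

For two $\sigma$-fields set
\[
\alpha(\mathcal A,\mathcal B)=\sup_{E\in\mathcal A,\,F\in\mathcal B}
|\P(E\cap F)-\P(E)\P(F)|,\qquad
\rho(\mathcal A,\mathcal B)=\sup_{f\in L^2(\mathcal A),\,g\in L^2(\mathcal B)}
|\operatorname{corr}(f,g)| .
\]
Then $4\alpha\le\rho$. Davydov's inequality \cite{Dav} gives
\begin{equation}\label{eq:dav}
|\cov(f,g)|\le C\,\alpha(\mathcal A,\mathcal B)^{1/4}\,\|f\|_4\,(\var g)^{1/2}.
\end{equation}
For $d=1$, let $\alpha(n)$ and $\rho(n)$ be the coefficients of the pair
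$\F_{(-\infty,0]},\F_{[n,\infty)}$. The process is \emph{strongly mixing} if
$\alpha(n)\to0$ and \emph{$\rho$-mixing} if $\rho(n)\to0$. For $d\ge1$, let
$\alpha^*(n)$ and $\rho^*(n)$ be the suprema of the coefficients of
$\F_S,\F_T$ over all sets with $\dist(S,T)\ge n$, whatever their size or
shape. See \cite{B05} for background.

\subsection{Functions on the circle}\label{sec:circle}
Let $\tilde v$ denote the conjugate function of $v$. By \cite{S75}, VMO
consists of the functions $u+\tilde v$ with $u,v\in C(\T)$, and the reader
may take this as the definition. The space $H^\infty+C(\T)$ is a closed
algebra and equals the closure of $\bigcup_n z^{-n}H^\infty$ in $L^\infty$.
A function belongs to $QC$ if both it and its complex conjugate lie in
$H^\infty+C(\T)$; one has $QC=\mathrm{VMO}\cap L^\infty$. We use the
following facts; see \cite{S73,S75,Gar,Pel}.
\begin{itemize}
\item[(F1)] A unimodular function is in $QC$ if and only if it equals
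$z^\nu e^{iv}$ with $\nu\in\Z$ and real $v\in\mathrm{VMO}$.
\item[(F2)] An inner function is in $QC$ if and only if it is a finite
Blaschke product.
\item[(F3)] For $\varphi\in L^\infty$, the distance from $\varphi$ to
$H^\infty$ is the supremum of $|\int_\T\varphi\,zfg|$ over unit vectors
$f,g\in H^2$ (Nehari's theorem).
\end{itemize}
Our condition on the filter is the following.

\medskip\noindent
\emph{Condition} {\bf (VMO)}: Relation \eqref{eq:main} holds a.e., with a
polynomial $Q$ whose zeros, if any, lie on $\T$.
\medskip

The Gaussian benchmark is formulated in terms of
$r(n)=\|P_{(-\infty,0]}P_{[n,\infty)}\|$.

\begin{theorem}[\cite{HS,S72,KR}]\label{thm:HS}
Let $d=1$. Then $r(n)\to0$ if and only if \eqref{eq:HS} holds with real
$w\in\mathrm{VMO}$ and a polynomial $Q$ whose zeros lie on $\T$. If $Z_0$ is
Gaussian, then $\rho(n)=r(n)\le2\pi\alpha(n)$.
\end{theorem}

\subsection{Conditions on the innovations}
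Suppose that the law $\mu$ of $Z_0$ has a density $p$ that is absolutely
continuous on $\R$. The \emph{score} is $s=-p'/p$, and the \emph{Fisher
information} is $I=\E s(Z_0)^2$. If there is no such density, we put
$I=\infty$. For \emph{causal} filters, that is, when $a_j=0$ for $j<0$, the
following assumption will be enough.

\medskip\noindent
\emph{Condition} {\bf (PF)}: $I<\infty$, and the Poincar\'e inequality
$\var\phi(Z_0)\le C_P\,\E\phi'(Z_0)^2$ holds for all Lipschitz $\phi$.
\medskip

Since $\var Z_0=1$, we have $I\ge1$ and $C_P\ge1$. The Poincar\'e inequality
holds for every log-concave density \cite{Bob}, and it implies an
exponential moment \cite{BU}.

For two-sided filters and for fields we need a little more. Assume that
$J=\{p>0\}$ is an interval. Let $W$ be the Hilbert space of locally
absolutely continuous functions on $J$ with
$\|\phi\|_W^2=\|\phi\|^2+\|\phi'\|^2<\infty$, the norms being those of
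$L^2(\mu)$.

\medskip\noindent
\emph{Condition} {\bf (S)}: The density $p$ is absolutely continuous on
$\R$, the set $J$ is an interval, and for some $\kappa<\infty$:
\begin{itemize}
\item[(a)] $\|s\phi\|\le\kappa\|\phi\|_W$ for all $\phi\in W$;
\item[(b)] for every $f\in L^2(\mu)$ with mean zero, the function
$\phi_f(x)=p(x)^{-1}\int_x^\infty f\,d\mu$ lies in $W$, and
$\|\phi_f\|_W\le\kappa\|f\|$.
\end{itemize}

Note that $s\phi_f-\phi_f'=f$. Under {\bf (S)} one may integrate by parts:
\begin{equation}\label{eq:ibp}
\int\psi'\phi\,d\mu=\int\psi\,(s\phi-\phi')\,d\mu,\qquad \phi,\psi\in W .
\end{equation}
Indeed, $(p\phi\psi)'$ is Lebesgue integrable, so $p\phi\psi$ has limits at
the ends of $J$. These limits vanish, because $(1+|s|)p\phi\psi$ is
integrable while $1+|s|$ is not integrable near either end.

Condition {\bf (S)} implies {\bf (PF)}: take $\phi=1$ in (a), and take
$\phi=\phi_f$ with $f=\psi-\int\psi\,d\mu$ in \eqref{eq:ibp}. The next lemma
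makes {\bf (S)} easy to check.

\begin{lemma}\label{lem:check}
Let $p=e^{-V-U}$ on an open interval $J$ and $p=0$ elsewhere. Assume that
$U$ is bounded and Lipschitz, that $V\in C^2(J)$ is convex and tends to
infinity at both ends of $J$, and that $V''\le\theta V'^2+C$ for some
$\theta\in(0,1)$. Then {\bf (S)} holds.
\end{lemma}

\begin{proof}
First let $U=0$, so that $s=V'$. For $\phi\in W$ with compact support in
$J$, integration by parts gives
\[
\|s\phi\|^2=\int(V''\phi^2+2s\phi\phi')\,d\mu,\qquad
\|s\phi-\phi'\|^2=\|\phi'\|^2+\int V''\phi^2d\mu\ge\|\phi'\|^2 .
\]
The first identity and the bound on $V''$ give (a) for such $\phi$.

These functions are dense in $W$. To see this, truncate $\phi$ to make it
bounded, and multiply by piecewise linear cut-offs. At an infinite end the
cut-offs clearly have small energy. Near a finite end $x_0$, the function
$q=e^{-\theta V}$ satisfies $q''\ge-C$ and tends to zero. Hence
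$q(x)\le C|x-x_0|$ and $p(x)=o(|x-x_0|)$, so the cut-offs have small energy
there as well. Fatou's lemma now gives (a) on $W$. In particular $p'$ is
integrable, and $p$ is absolutely continuous on $\R$.

Let $f\in C_c(J)$ have mean zero. Then $\phi_f$ has compact support, and the
second identity gives $\|\phi_f'\|\le\|f\|$. If $\psi'=\phi_f$, then the
Poincar\'e inequality for log-concave laws gives
\[
\|\phi_f\|^2=\int\psi f\,d\mu\le C_P^{1/2}\|\phi_f\|\,\|f\| .
\]
Part (b) follows by approximation.

In general write $p=gp_0$, where $p_0$ is the density proportional to
$e^{-V}$. Both $g$ and $1/g$ are bounded and Lipschitz on $J$. The scores of
$p$ and $p_0$ differ by a bounded function, and
$\phi_f^{\,p}=g^{-1}\phi_{fg}^{\,p_0}$. Hence (a) and (b) pass from $p_0$ to
$p$.
\end{proof}

\section{The leakage coefficients}\label{sec:leak}
The \emph{leakage} of a closed subspace $H\subset\ell^2$ out of a set
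$\Lambda\subset\Z^d$ is
\[
\lambda(H,\Lambda)=\sup\{\|\Pi_{\Lambda^c}b\|:\ b\in H,\ \|b\|\le1\}.
\]
Splitting an inner product over $\Lambda$ and $\Lambda^c$, we get
\begin{equation}\label{eq:angle}
|\la b,b'\ra|\le\big(\lambda(H,\Lambda)+\lambda(H',\Lambda^c)\big)\,
\|b\|\,\|b'\|,\qquad b\in H,\ b'\in H' .
\end{equation}
For $d=1$, the \emph{leakage coefficients} of the filter are
\[
\lambda_+(n)=\|\Pi_{[n,\infty)}P_{(-\infty,0]}\|,\qquad
\lambda_-(n)=\|\Pi_{(-\infty,0]}P_{[n,\infty)}\| .
\]
They measure the linear correlation of the past of $X$ with the future of
$Z$, and of the future of $X$ with the past of $Z$.

\begin{lemma}\label{lem:vmo}
Condition {\bf (VMO)} holds if and only if $\lambda_+(n)\to0$ and
$\lambda_-(n)\to0$.
\end{lemma}

\begin{proof}
Each of the two conditions implies \eqref{eq:HS}. For {\bf (VMO)} this is
obvious. For the other one it follows from Theorem~\ref{thm:HS}, since
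$r(2n-1)\le\lambda_+(n)+\lambda_-(n)$ by \eqref{eq:angle}. So assume
\eqref{eq:HS}. Then $O=Qe^{w+i\tilde w}$ is an outer function in $H^2$ with
$|O|=|A|$, and $\Theta=A/O$ is unimodular.

Complexify $\ell^2$ and identify $e_j$ with $z^{-j}$. Then $X_t$ corresponds
to $z^{-t}A$. By Beurling's theorem,
\[
H_{(-\infty,0]}=(A/O)\,H^2,\qquad
H_{[n,\infty)}=z^{-n}(A/\bar O)\,\overline{H^2}.
\]
Therefore (F3) gives
\[
\lambda_+(n)=\dist(z^{n-1}A/O,H^\infty),\qquad
\lambda_-(n)=\dist(z^{n-1}\bar A/O,H^\infty).
\]
Both tend to zero if and only if $\Theta$ and $\bar\Theta\,\bar O/O$ belong
to $H^\infty+C(\T)$. The unimodular function $\bar O/O$ is a constant
multiple of $z^{-\deg Q}e^{-2i\tilde w}$. By (F1) it is invertible in
$H^\infty+C(\T)$. Hence the condition says that $\Theta\in QC$. By (F1)
again, this is equivalent to {\bf (VMO)} for $A=\Theta Qe^{w+i\tilde w}$.
\end{proof}

The next theorem extends \eqref{eq:angle} from linear to arbitrary
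functions.

\begin{theorem}\label{thm:key}
Let $H,H'$ be closed subspaces of $\ell^2$ and let $\Lambda\subset\Z^d$. Put
$\vep=\lambda(H,\Lambda)$ and $\vep'=\lambda(H',\Lambda^c)$.
\begin{enumerate}
\item If {\bf (S)} holds, then $\rho(\F(H),\F(H'))\le K(\vep+\vep')$ with
$K=(1+\kappa)^2$.
\item If {\bf (PF)} holds and $\vep=0$, then
$\rho(\F(H),\F(H'))\le(C_PI)^{1/2}\vep'$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof of (1) starts from the covariance representation of Helffer and
Sj\"ostrand \cite{HeS}. Comparing a variance with the $H^{-1}$-norm of the
gradient goes back to Lions and Ne\v cas \cite{Nec}; see \cite{BK} for
log-concave measures. What matters below is that the comparison holds for
each coordinate separately, with the same $H^{-1}$-norm for all coordinates.
\end{remark}

\begin{proof}
Smooth compactly supported functions of finitely many variables
$\la b,Z\ra$, $b\in H$, are dense in $L^2(\F(H))$. So let $f$ and $g$ be such
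functions for $H$ and $H'$, and take both subspaces finite-dimensional.
Replace each vector $b$ by $\Pi_Bb$, where $B$ is a large cube. As
$B\uparrow\Z^d$, the functions converge in $L^2$ and the two leakages
converge. Moreover, the property $\vep=0$ is preserved. Hence we may work
with a finite index set. Then $f$ and $g$ are smooth and bounded with
bounded gradients, and
\[
\nabla f\in H,\qquad\nabla g\in H'\qquad\text{at every point.}
\]

\emph{Proof of (1).} Let $\partial$ be differentiation, viewed as a closed
operator in $L^2(\mu)$ with domain $W$. Its kernel consists of the
constants. Its range contains $C_c(J)$ and is therefore dense, so
$\partial^*$ is injective. By \eqref{eq:ibp}, $\partial^*\phi=s\phi-\phi'$
for $\phi\in W$.

Conversely, let $\phi$ be in the domain of $\partial^*$. Then
$u=\partial^*\phi$ has mean zero and $\partial^*\phi_u=u$, so that
$\phi=\phi_u\in W$. Thus $\partial^*$ has domain $W$, and
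\[
\kappa^{-1}\|\phi\|_W\le\|\partial^*\phi\|\le(1+\kappa)\|\phi\|_W .
\]
For the self-adjoint operators $N=\partial^*\partial$ and
$\tilde N=\partial\partial^*$, this gives the form inequalities
\begin{equation}\label{eq:forms}
K^{-1}(1+N)\le\tilde N\le K(1+N).
\end{equation}
In the polar decomposition $\partial=\mathcal UN^{1/2}$, the operator
$\mathcal U$ maps the functions of mean zero unitarily onto $L^2(\mu)$, and
$\tilde N=\mathcal UN\mathcal U^*$.

Pass to the product space, where a subscript $j$ means that an operator acts
on the $j$th variable. Put
\[
L=\sum_iN_i,\qquad L^{(j)}=\tilde N_j+\sum_{i\ne j}N_i,\qquad
B_j=N_jL^{-1}.
\]
Here $B_j$ is defined by the joint spectral theorem and is zero on the
constants. The operators $B_j$ are bounded and non-negative. Their sum is
the projection onto the functions of mean zero. With
$B_\Lambda=\sum_{j\in\Lambda}B_j$, we thus have
\begin{equation}\label{eq:cov}
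\cov(f,g)=\la f,B_\Lambda g\ra+\la f,B_{\Lambda^c}g\ra .
\end{equation}

The function $N_j^{1/2}f$ has mean zero in the $j$th variable. On such
functions, $\mathcal U_j$ is unitary and transforms $L$ into $L^{(j)}$.
Hence
\[
\la f,B_jf\ra=\la N_j^{1/2}f,L^{-1}N_j^{1/2}f\ra
=\la\partial_jf,(L^{(j)})^{-1}\partial_jf\ra .
\]
By \eqref{eq:forms}, $K^{-1}(1+L)\le L^{(j)}\le K(1+L)$. Inversion reverses
the order of positive operators, so
\begin{equation}\label{eq:two}
K^{-1}\|v_j\|^2\le\la f,B_jf\ra\le K\|v_j\|^2,\qquad
v_j=(1+L)^{-1/2}\partial_jf .
\end{equation}

The operator $(1+L)^{-1/2}$ does not depend on $j$. For $c\perp H$ we
therefore have $\sum_jc_jv_j=(1+L)^{-1/2}\la c,\nabla f\ra=0$. So the random
vector $v=(v_j)$ lies in $H$ almost surely, and
$|\Pi_{\Lambda^c}v|\le\vep|v|$. Both sides of \eqref{eq:two} now yield
\[
\la f,B_{\Lambda^c}f\ra\le K\,\E|\Pi_{\Lambda^c}v|^2
\le K\vep^2\,\E|v|^2\le K^2\vep^2\var f .
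\]
In the same way, $\la g,B_\Lambda g\ra\le K^2\vep'^2\var g$. Trivially
$\la f,B_\Lambda f\ra\le\var f$ and $\la g,B_{\Lambda^c}g\ra\le\var g$.
Part (1) follows by applying the Cauchy--Schwarz inequality to each term of
\eqref{eq:cov}.

\emph{Proof of (2).} Put $c=C_PI\ge1$. We may assume $\vep'<1$. Then there
is a matrix $M$ such that $\Pi_\Lambda b=M\Pi_{\Lambda^c}b$ for all
$b\in H'$, and $\|M\|^2\le\tau=\vep'^2/(1-\vep'^2)$.

Let $\mathcal G=\sigma(Z_j,j\in\Lambda)$ and $\bar g=\E(g\mid\mathcal G)$.
For $i\notin\Lambda$, integration by parts gives
\[
\E(\partial_ig\mid\mathcal G)=\E\big((g-\bar g)\,s(Z_i)\mid\mathcal G\big).
\]
The variables $s(Z_i)$, $i\notin\Lambda$, are orthogonal, have second moment
$I$, and are independent of $\mathcal G$. By Bessel's inequality,
\[
|\nabla\bar g|^2=\big|M\,\E(\Pi_{\Lambda^c}\nabla g\mid\mathcal G)\big|^2
\le\tau I\var(g\mid\mathcal G).
\]
The Poincar\'e inequality holds for product measures with the same
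constant. Hence $\var\bar g\le c\tau(\var g-\var\bar g)$, that is,
\[
\var\bar g\le\frac{c\tau}{1+c\tau}\var g\le c\,\vep'^2\var g .
\]
Since $\vep=0$, the function $f$ is $\mathcal G$-measurable and
$\cov(f,g)=\cov(f,\bar g)$. This proves (2).
\end{proof}

\section{Mixing criteria for linear processes and fields}\label{sec:main}

\subsection{Linear processes}

\begin{theorem}\label{thm:main}
Let $d=1$ and let $Z_0$ be non-Gaussian. Assume one of the following:
\begin{itemize}
\item {\bf (S)} holds;
\item {\bf (PF)} holds and the filter is causal.
\end{itemize}
Then the following statements are equivalent.
\begin{enumerate}
\item $(X_t)$ is strongly mixing.
\item $(X_t)$ is $\rho$-mixing.
\item The filter satisfies {\bf (VMO)}.
\end{enumerate}
In the first and second case, respectively, we have for all $n\ge1$
\begin{equation}\label{eq:rates}
\rho(2n-1)\le K\big(\lambda_+(n)+\lambda_-(n)\big),\qquad
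\rho(n)\le(C_PI)^{1/2}\lambda_-(n).
\end{equation}
The implication $(1)\Rightarrow(3)$ holds for every non-Gaussian $Z_0$ with
$\E Z_0^4<\infty$.
\end{theorem}

\begin{remark}\label{rem:causal}
For a causal filter, the function $\Theta$ in the proof of
Lemma~\ref{lem:vmo} is the inner factor of $A\in H^2$. By (F2), {\bf (VMO)}
then says that \eqref{eq:HS} holds, that $A$ has finitely many zeros in the
open disc, and that $A$ has no singular inner factor. If $A$ is outer, then
$\lambda_-(n)=r(n)$. Under {\bf (PF)} we obtain
\[
r(n)\le\rho(n)\le(C_PI)^{1/2}\,r(n).
\]
For Gaussian noise $C_PI=1$, and this is the identity of Kolmogorov and
Rozanov.
\end{remark}

The criterion cannot be extended to much wider classes of innovations. Let
$\mathcal D$ be the set of functions with real Taylor coefficients that are
analytic in the open unit disc, and continuous and zero-free on its closure.
These are transfer functions of causal invertible filters. They have
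continuous logarithms, so they satisfy {\bf (VMO)}.

\begin{theorem}\label{thm:sharp}
Let $Z_0$ have any law with mean zero and unit variance. If $(X_t)$ is
strongly mixing for every $A\in\mathcal D$, then $I<\infty$ and
$\E e^{t|Z_0|}<\infty$ for some $t>0$.
\end{theorem}

In particular, let $Z_0$ be log-concave and non-Gaussian. Then {\bf (VMO)}
characterizes the strongly mixing causal filters if and only if $I<\infty$.

\subsection*{A discussion of related results}
A representative earlier result is that of Pham and Tran \cite{PT}. They
consider a causal, absolutely summable filter without zeros in the closed
disc, a density of bounded variation, and $\E|Z_0|^\delta<\infty$. They
prove absolute regularity, which implies strong mixing, provided that
\[
\sum_{j}\Big(\sum_{k\ge j}|a_k|\Big)^{\delta/(1+\delta)}<\infty .
\]
If $a_j$ is of order $j^{-\gamma}$, this requires $\gamma>2$. Their proof
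compares laws in total variation. Such a comparison cannot reach
{\bf (VMO)}: already in the Gaussian case, absolute regularity is strictly
stronger than \eqref{eq:HS}; see \cite[Chapter IV]{IR}.

The results of \cite{Gor,Wi,PT} do cover heavy-tailed and uniform
innovations. By Theorem~\ref{thm:sharp}, {\bf (VMO)} is not sufficient for
those laws, and we do not determine the right criterion for them. A gap also
remains between {\bf (PF)} or {\bf (S)} and the conclusion of
Theorem~\ref{thm:sharp}.

That the law of a non-Gaussian linear process carries information on the
phase of $A$ is well known from the theory of deconvolution; see Lii and
Rosenblatt \cite{LR}. Theorem~\ref{thm:main} identifies the effect of the
phase on strong mixing.

\subsection{Linear random fields}
Let $E_n(A)$ be the uniform distance from $A$ to the trigonometric
polynomials with frequencies in $[-n,n]^d$.

\begin{theorem}\label{thm:field}
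Let $d\ge1$. Assume that $Z_0$ is non-Gaussian and satisfies {\bf (S)}, and
that $|A|\ge c>0$ a.e. Then the following statements are equivalent.
\begin{enumerate}
\item $\alpha^*(n)\to0$.
\item $\rho^*(n)\to0$.
\item $A$ coincides a.e.\ with a continuous function on $\T^d$.
\end{enumerate}
In this case $\rho^*(2n+1)\le2K\,E_n(A)/c$.
\end{theorem}

For a Gaussian field with $|A|\ge c$, the corresponding condition is
continuity of $|A|$; see Rosenblatt \cite{Ros} for sufficiency and Bradley
\cite{B92} for necessity. The equivalence of (1) and (2) is known in greater
generality \cite{B93}. The classical bounds for non-Gaussian linear fields
depend on the sizes of the two index sets \cite{Dou}, whereas the bound
above does not.

\section{Examples}\label{sec:ex}

\subsection{Innovation laws}
After standardization, Lemma~\ref{lem:check} applies with $U=0$ to the
logistic, Gumbel and hyperbolic laws. It also applies to gamma and beta laws
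whose shape parameters exceed $2$, which is exactly the range in which
$I<\infty$. With a compactly supported $U$, it covers finite normal mixtures
and the densities proportional to $e^{-|x|^q}$, $q\ge1$. In the examples
below, $Z_0$ is non-Gaussian and satisfies {\bf (S)}.

\subsection{Summable filters}
If $a\in\ell^1(\Z^d)$ and $A$ has no zeros on $\T^d$, then
Theorem~\ref{thm:field} gives
\[
\rho^*(2n+1)\le C\sum_{|j|>n}|a_j|\to0 .
\]
No rate of decay is needed.

For instance, let $a_j=(1+j)^{-\gamma}$, $j\ge0$, with $\gamma>1$. The
coefficients are positive and strictly decreasing, so $A$ has no zeros on
$\T$. Thus $\rho(n)\le Cn^{1-\gamma}$. This order is exact. The sums of
$X_t$ over $-n<t\le0$ and over $n\le t<2n$ have variances $O(n)$ and
covariance at least $n^2a_{3n}$.

\subsection{An unbounded spectral density}
Let $A(z)=(1-\log(1-z))^\gamma$ with $\gamma>0$. Near $z=1$, the function
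$\log A$ differs from $\gamma\log\log(1/|1-z|)$ by a continuous function, so
it belongs to VMO. The process is therefore $\rho$-mixing, although
$\sum_j|a_j|=\infty$. By Theorem~\ref{thm:field}, $\alpha^*(n)$ does not
tend to zero.

\subsection{The effect of the phase}
If $|A|=1$, then $(X_t)$ is white noise, and it would be iid for Gaussian
innovations. In our setting it is strongly mixing if and only if
$A\in\mathrm{VMO}$. This excludes the fractional delay
$A(e^{ix})=e^{i\tau x}$, $|x|<\pi$, $\tau\notin\Z$, which has a jump.

Next take
\[
A(z)=(1-z)^3\exp\Big(\frac{z+1}{z-1}\Big).
\]
This filter is causal. It is absolutely summable, since $A'$ is bounded in
the disc. The process has the covariances of a moving average of order $3$.
But $A$ has a singular inner factor, so by Remark~\ref{rem:causal} the
process is not strongly mixing.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:p1}

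\subsection{Sufficiency}
Apply Theorem~\ref{thm:key}(1) with $H=H_{(-\infty,0]}$,
$H'=H_{[2n-1,\infty)}$ and $\Lambda=(-\infty,n-1]$. By stationarity,
$\vep=\lambda_+(n)$ and $\vep'=\lambda_-(n)$. This gives the first bound in
\eqref{eq:rates}.

For a causal filter, take $H'=H_{[n,\infty)}$ and $\Lambda=(-\infty,0]$
instead. Then $\vep=0$, and Theorem~\ref{thm:key}(2) gives the second bound.
By Lemma~\ref{lem:vmo}, (3) implies (2). Clearly (2) implies (1).

\subsection{Necessity}
We state the main estimate for all $d$, since it is needed for fields as
well. For $T\subset\Z^d$ put $T(m)=\{j:\ j+[-m,m]^d\subset T\}$, where cubes
are taken in $\Z^d$.

\begin{proposition}\label{prop:nec}
Assume that $Z_0$ is non-Gaussian, $\E Z_0^4<\infty$ and $A\ne0$ a.e. There
are a constant $C$ and a sequence $\gamma_m\to0$ such that, for all
$S,T\subset\Z^d$ and $m\ge1$,
\[
\|\Pi_{T(m)}P_S\|\le C\big(\alpha(\F_S,\F_T)^{1/4}+\gamma_m\big).
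\]
\end{proposition}

\begin{proof}
Fix a finitely supported unit vector $c$ with support in $T(m)$. We will
construct an $\F_T$-measurable variable of bounded variance whose projection
onto the linear forms is close to $\la c,Z\ra$. All constants depend only on
the law of $Z_0$.

\emph{Step 1: the construction.} There is $\phi\in C_c^\infty(\R)$ with
\begin{equation}\label{eq:phi}
\E\phi'(Z_0)=1,\qquad\E Z_0\phi(Z_0)=0 .
\end{equation}
Otherwise there would be a constant $k$ with
$\E\phi'(Z_0)=k\,\E Z_0\phi(Z_0)$ for all such $\phi$. Approximating
$\phi(x)=x$ would give $k=1$, and $Z_0$ would be Gaussian by Stein's
characterization.

Since $A\ne0$ a.e., we have $H_{\Z^d}=\ell^2$. Hence
$\gamma_m=\dist(e_0,H_{[-m,m]^d})\to0$. Let $f_j=P_Te_j=(f_{ji})_i$ and
$F_j=\la f_j,Z\ra$. By stationarity,
\begin{equation}\label{eq:close}
\|f_j-e_j\|\le\gamma_m,\qquad j\in T(m).
\end{equation}
Since $(f_{ji})$ is the matrix of an orthogonal projection, the row and
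column sums of $(f_{ji}^2)$ are at most $1$. Define the $\F_T$-measurable
variable
\[
G=\sum_jc_j\,\phi(F_j).
\]

\emph{Step 2: the variance of $G$.} Put $F_j^{(i)}=F_j-f_{ji}Z_i$ and
$G^{(i)}=\sum_jc_j\phi(F_j^{(i)})$. Further put
\[
\Delta_i=\sum_jc_jf_{ji}\,\phi'(F_j^{(i)}),\qquad w_i=\sum_j|c_j|f_{ji}^2 .
\]
The variables $G^{(i)}$ and $\Delta_i$ are independent of $Z_i$. The Schur
test gives $\sum_iw_i^2\le1$. By Taylor's formula,
\[
|G-G^{(i)}-Z_i\Delta_i|\le Cw_iZ_i^2,\qquad
\Big|\Delta_i-\sum_jc_jf_{ji}\,\phi'(F_j)\Big|\le Cw_i|Z_i| .
\]
The last sum is the $i$th coordinate of $P_T$ applied to the vector
$(c_j\phi'(F_j))_j$, whose norm is at most $\|\phi'\|_\infty$. Therefore
$\sum_i\E\Delta_i^2\le C$. The Efron--Stein inequality now gives
\begin{equation}\label{eq:varG}
\var G\le\sum_i\E(G-G^{(i)})^2
\le C\sum_i\big(\E\Delta_i^2+w_i^2\,\E Z_0^4\big)\le C .
\end{equation}

\emph{Step 3: the linear part of $G$.} For $j\in T(m)$ let
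$\Gamma_{ji}=\E\,\phi(F_j)Z_i$ and $u_j=\E\phi'(F_j)$. By \eqref{eq:phi} and
\eqref{eq:close},
\[
|u_j-1|+|\Gamma_{jj}|+|f_{jj}-1|\le C\gamma_m .
\]
For $i\ne j$, an expansion around $F_j^{(i)}$ gives
$|\Gamma_{ji}-u_jf_{ji}|\le Cf_{ji}^2$. Thus
\[
\Gamma_{ji}=u_j(f_{ji}-\delta_{ji})+R_{ji},\qquad
|R_{jj}|\le C\gamma_m,\qquad|R_{ji}|\le Cf_{ji}^2\quad(i\ne j).
\]
By \eqref{eq:close}, the off-diagonal part of $(|R_{ji}|)$ has row sums at
most $C\gamma_m^2$. Its column sums are at most $C$. So
$\|R\|\le C\gamma_m$ by the Schur test. It follows that the vector
$g=(\E\,GZ_i)_i$ satisfies
\begin{equation}\label{eq:linG}
\|g-(P_Tc-c)\|\le C\gamma_m .
\end{equation}

\emph{Step 4: conclusion.} The variable $G'=\la P_Tc,Z\ra-G$ is
$\F_T$-measurable, and $\var G'\le C$ by \eqref{eq:varG}. Let $b\in H_S$ be
a unit vector. Then $\E\la b,Z\ra^4\le3+\E Z_0^4$. By \eqref{eq:linG} and
\eqref{eq:dav},
\[
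|\la b,c\ra|\le|\cov(\la b,Z\ra,G')|+C\gamma_m
\le C\alpha(\F_S,\F_T)^{1/4}+C\gamma_m .
\]
Taking the supremum over $b$ and $c$ completes the proof.
\end{proof}

Now assume (1), with $Z_0$ non-Gaussian and $\E Z_0^4<\infty$. The moment
condition is automatic under {\bf (PF)} or {\bf (S)}. Applying
\eqref{eq:dav} to linear forms gives $r(n)\to0$. By Theorem~\ref{thm:HS},
$A\ne0$ a.e.

Apply Proposition~\ref{prop:nec} with $S=(-\infty,0]$ and $T=[n,\infty)$,
and then with the two sets interchanged. We obtain
\[
\lambda_\pm(n+m)\le C\big(\alpha(n)^{1/4}+\gamma_m\big).
\]
So both leakage coefficients tend to zero, and (3) follows from
Lemma~\ref{lem:vmo}. \qed

\section{Proof of Theorem~\ref{thm:field}}\label{sec:p2}
For finitely supported $x$, put $\mathbf Ax=(\sum_tx_ta_{t-j})_j$. This
operator is unitarily equivalent to multiplication by $A$. In particular,
$\|\mathbf Ax\|\ge c\|x\|$.

\subsection{Sufficiency}
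Assume (3), and let $\dist(S,T)\ge2n+1$. Put
$\Lambda=\{j:\dist(j,S)\le n\}$. If $x$ is supported in $S$, then a
trigonometric polynomial with frequencies in $[-n,n]^d$ maps $x$ to a vector
supported in $\Lambda$. Hence
\[
\|\Pi_{\Lambda^c}\mathbf Ax\|\le E_n(A)\|x\|\le c^{-1}E_n(A)\|\mathbf Ax\| .
\]
So $\lambda(H_S,\Lambda)\le E_n(A)/c$, and likewise
$\lambda(H_T,\Lambda^c)\le E_n(A)/c$. Theorem~\ref{thm:key}(1) gives the
stated bound. Since $E_n(A)\to0$, statements (2) and (1) follow.

\subsection{Necessity}
Assume (1). Define
\[
\lambda^*(n)=\sup\{\|\Pi_TP_S\|:\ \dist(S,T)\ge n\}.
\]
Proposition~\ref{prop:nec} with $T=\{t:\dist(t,S)\ge n\}$ gives
$\lambda^*(n+m)\le C(\alpha^*(n)^{1/4}+\gamma_m)$. Thus $\lambda^*(n)\to0$.

We first show that $A$ is bounded, by a random sign argument as in
\cite{B92}. Choose $n$ with $\lambda^*(n)\le1/4$. By \eqref{eq:angle}, if
$\dist(S,T)\ge2n$, then
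\[
\|b+b'\|^2\le3\|b-b'\|^2,\qquad b\in H_S,\ b'\in H_T .
\]
Let $x$ be finitely supported in one coset of $2n\Z^d$. Then
$\|\mathbf Ax\|^2\le3\|\mathbf A(\sigma x)\|^2$ for every choice of signs
$\sigma=(\sigma_t)$. Averaging over the signs gives
$\|\mathbf Ax\|^2\le3\|a\|^2\|x\|^2$. There are finitely many cosets, so
$\mathbf A$ is bounded and $A\in L^\infty$.

To prove continuity, let $D_\theta$ be multiplication by
$e^{i\theta\cdot t}$ on the complex space $\ell^2$. The norm of the
commutator $[D_\theta,\mathbf A]$ is the $L^\infty$-distance between $A$ and
its translate by $\theta$. Fix $q\ge3$ and $n\ge1$, and let
$\sum_k|\theta_k|\le2\pi/(qn)$. For $l\in\Z/q\Z$ put
\[
S_l=\{t:\ \theta\cdot t\in[2\pi l/q,\,2\pi(l+1)/q)\bmod2\pi\},\qquad
D=\sum_le^{2\pi il/q}\,\Pi_{S_l}.
\]
Then $\|D_\theta-D\|\le2\pi/q$, and
\[
[D,\mathbf A]=\sum_{k,l}\big(e^{2\pi ik/q}-e^{2\pi il/q}\big)\,
\Pi_{S_k}\mathbf A\,\Pi_{S_l}.
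\]
The terms with $k=l$ vanish. Those with $k=l+1$ have orthogonal domains and
orthogonal ranges, so their sum has norm at most $2\pi\|A\|_\infty/q$. The
same holds for $k=l-1$. For all other terms $\dist(S_k,S_l)\ge n$, so each
has norm at most $2\lambda^*(n)\|A\|_\infty$. Altogether,
\[
\|[D_\theta,\mathbf A]\|\le\big(8\pi/q+2q^2\lambda^*(n)\big)\|A\|_\infty .
\]
Choose first $q$ and then $n$ large. We see that the translates of $A$
converge to $A$ in $L^\infty$ as $\theta\to0$. Hence the Fej\'er means of
$A$ converge uniformly, which proves (3). \qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:p3}
For two random sequences, $\alpha$ is the supremum of $|\cov(f,g)|$ over
continuous $[0,1]$-valued functions of finitely many coordinates. Similarly,
bounded continuous functions of finitely many coordinates suffice to compute
$\rho$. Both coefficients are therefore lower semicontinuous under
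convergence of the joint finite-dimensional distributions. We use this fact
repeatedly.

\subsection{A uniform bound}
Let $Z'=(Z_j')$ be an independent copy of $(Z_j)$. We claim that there is
$\vep>0$ such that
\begin{equation}\label{eq:unif}
\rho\big(\sigma(Z'),\sigma(Y)\big)\le\tfrac12,\qquad
Y_t=Z_t+\vep\sum_jg_{t-j}Z_j',
\end{equation}
whenever $(g_j)$ is real and is the Fourier coefficient sequence of a
function $\hat g\in C(\T)$ with $\|\hat g\|_\infty\le1$. Passing to Fej\'er
means, we may assume that $\hat g$ is a trigonometric polynomial.

The set $\mathcal D$ is open in a real Banach space with the uniform norm.
By assumption, it is covered by the relatively closed sets
$\{A\in\mathcal D:\alpha(n)\le1/12\}$, $n\ge1$. By Baire's theorem, one of
these sets contains a ball. Fix the corresponding $n$. We may take the
centre of the ball to be a polynomial $A_0\in\mathcal D$.

There is $\vep\in(0,1)$, independent of $g$, such that the ball contains
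\[
A=A_0\,(1+\vep z^{2l}\hat g)
\]
for all large $l$. For this filter, $X$ is obtained by applying the filter
$A_0$ to the sequence
\[
Y_t^{(l)}=Z_t+\vep\sum_jg_{t-2l-j}Z_j .
\]
Since $A$ is outer, $Z_{j-l}$ is $\F_{(-\infty,0]}$-measurable for $j\le l$.
The Taylor coefficients of $1/A_0$ are summable. Hence, for fixed $t$, the
$L^2$-distance from $Y^{(l)}_{t+l}$ to the span of $(X_u)_{u\ge n}$ tends to
zero as $l\to\infty$. The finite-dimensional distributions of
$((Z_{j-l})_j,(Y^{(l)}_{t+l})_t)$ converge to those of $(Z',Y)$. By lower
semicontinuity,
\[
\alpha\big(\sigma(Z'),\sigma(Y)\big)\le1/12 .
\]

We pass from $\alpha$ to $\rho$ by a standard central limit argument;
compare \cite{Wit,B93}. Take square integrable functions of finitely many
coordinates of $Z'$ and of $Y$, with correlation $\varrho\ge0$. Widely
spaced shifts of this pair are iid. Their centred and normalized sums
converge to a Gaussian pair with correlation $\varrho$. The events that the
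components of this pair are positive have covariance
$(2\pi)^{-1}\arcsin\varrho$. This is at most $1/12$, so $\varrho\le1/2$.
This proves \eqref{eq:unif}.

\subsection{The Fisher information}
Take $g_j=1/N$ for $0\le j<N$ and $g_j=0$ otherwise. Put
$U_t=\sum_jg_{t-j}Z_j'$ and $M_N=N^{-1/2}\sum_{t=1}^NU_t$. Then
$\E U_t^2=1/N$, and $M_N$ is asymptotically normal with variance $2/3$. For
$\phi\in C_c^\infty(\R)$, Taylor's formula gives
\[
\frac1{\sqrt N}\sum_{t=1}^N\big(\phi(Y_t)-\E\phi(Z_0)\big)
=\frac1{\sqrt N}\sum_{t=1}^N\big(\phi(Z_t)-\E\phi(Z_0)\big)
+\vep\,\E\phi'(Z_0)\,M_N+o_P(1).
\]
Indeed, the quadratic remainder has $L^1$-norm $O(N^{-1/2})$. Replacing
$\phi'(Z_t)$ by its mean causes an error with $L^2$-norm $O(N^{-1/2})$.

The first two terms on the right are independent and asymptotically normal.
By \eqref{eq:unif} and lower semicontinuity, the Gaussian limits of the
left-hand side and of $M_N$ have correlation at most $1/2$ in absolute
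value. This means that
\[
2\vep^2\,(\E\phi'(Z_0))^2\le\var\phi(Z_0).
\]
By the Riesz representation theorem, the distributional derivative of $\mu$
equals $-s\mu$ for some $s\in L^2(\mu)$. Hence $\mu$ has an absolutely
continuous density with score $s$, and $I<\infty$. This last step is Huber's
characterization of finite Fisher information \cite[Theorem 4.2]{Hub}.

\subsection{The exponential moment}
Take $\hat g(e^{ix})=e^{iN\sin x}$. The coefficients $g_j$ are the Bessel
function values $J_j(N)$. They are real, and $\sup_j|g_j|\to0$ as
$N\to\infty$ by van der Corput's lemma. Since $|\hat g|=1$,
\[
\sum_tg_tY_t=\vep Z_0'+\sum_tg_tZ_t ,
\]
and the last sum is asymptotically standard normal. By \eqref{eq:unif} and
lower semicontinuity, the maximal correlation between $Z_0$ and $Z_0+\xi$ is
at most $1/2$, where $\xi$ is an independent $N(0,\vep^{-2})$ variable.
Consequently, for bounded measurable $f$,
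\[
\tfrac34\var f(Z_0)\le\E\var\big(f(Z_0)\mid Z_0+\xi\big)
\le\E\big(f(Z_0)-f(Z_0+\xi)\big)^2 .
\]

Choose $t>0$ with $\E(e^{t|\xi|}-1)^2\le3/8$, and let
$f(x)=e^{t\min(|x|,R)}$. The right-hand side is then at most
$\frac38\E f(Z_0)^2$. Hence $\E f(Z_0)^2\le2(\E f(Z_0))^2$. The
Paley--Zygmund inequality gives
\[
\P\big(f(Z_0)\ge\tfrac12\E f(Z_0)\big)\ge\tfrac18 .
\]
On the other hand, $\P(|Z_0|>3)\le1/9$. Therefore $\E f(Z_0)\le2e^{3t}$ for
every $R$. Letting $R\to\infty$ shows that $\E e^{t|Z_0|}<\infty$. \qed

\end{document}
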